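\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}
\newtheorem{fact}[thm]{Fact}

\def\AA{\mathbb A}
\def\CC{\mathbb C}
\def\GG{\mathbb G}
\def\PP{\mathbb P}
\def\QQ{\mathbb Q}
\def\ZZ{\mathbb Z}
\def\aa{\mathcal A}
\def\bb{\mathcal B}
\def\dd{\mathcal D}
\def\mm{\mathcal M}
\def\pp{\mathcal P}
\def\fg{\mathfrak g}
\def\fh{\mathfrak h}
\def\fl{\mathfrak l}
\def\fp{\mathfrak p}
\def\one{\mathbf 1}
\def\DM{\mathrm{DM}}
\def\DMe{\mathrm{DM}^{\mathrm{eff}}}
\def\Pre{\mathrm{Pre}}
\def\Map{\mathrm{Map}}
\def\Hom{\mathrm{Hom}}
\def\Sym{\mathrm{Sym}}
\def\SP{\mathrm{SP}}
\def\CE{\mathrm{CE}}
\def\CH{\mathrm{CH}}
\def\Gal{\mathrm{Gal}}
\def\sing{\mathrm{Sing}}
\def\Oi{\Omega^\infty}
\def\tensor{\otimes}
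\def\pf{{\noindent \textit{Proof. }}}
\def\endpf{$\square$ \bigskip}

\begin{document}

\title[Correspondences from Motivic Homotopy Classes]{A Construction of Algebraic Correspondences from Motivic Homotopy Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{14F35, 14F42, 55P62}

\begin{abstract}
Let $Y$ be a simply connected smooth projective variety with trivial
Chow group of zero-cycles, for instance a rationally connected
variety. We show that a continuous map $X \to Y$ whose rationalization
respects the motivic Lie algebra is induced by algebraic
correspondences $X \leftarrow \Gamma \to Y$ with arbitrarily highly
connected first leg. This fails whenever $Y$ has a nonzero holomorphic
form of positive degree. For mixed Tate varieties over number fields we
deduce an analog of the Tate conjecture for homotopy classes: a class
is algebraic if and only if it is Galois invariant.
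\end{abstract}

\maketitle

\section{Introduction}

Our aim is to decide when a continuous map between algebraic varieties
comes from algebraic geometry. Fix an algebraically closed field
$k \subset \CC$. Varieties are reduced quasi-projective $k$-schemes,
possibly singular or reducible, and $|X|$ is the space $X(\CC)$.

Gartz \cite{gartz} attached to a pointed variety a differential graded
Lie algebra (d.g.l.) in a category of motives. It computes the rational
homotopy groups of a simply connected variety, and it accounts for
their Hodge and Galois structures. Morphisms of varieties respect these
structures, and we ask for a converse. For cohomology the converse is
the content of the Hodge and Tate conjectures, and there one must allow
correspondences in place of morphisms. We do the same for homotopy
classes.

\begin{defn}\label{def:alg}
A continuous map $f: |X| \to |Y|$ is {\bf algebraic} if for every $N$
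there are morphisms of varieties
\[ X \xleftarrow{\ p\ } \Gamma \xrightarrow{\ q\ } Y \]
and an $N$-connected continuous map $\sigma: |X| \to |\Gamma|$ with
$p\sigma \simeq \mathrm{id}$ and $q \sigma \simeq f$.
\end{defn}

Thus $p$ is $(N+1)$-connected. Once $N > 2 \dim X$ its section $\sigma$
is unique up to homotopy, so the correspondence determines the homotopy
class of $f$. The definition concerns the actual homotopy class, with
all of its torsion information.

We call $f$ {\it motivic} if its rationalization lifts to Gartz's
d.g.l., formed in Voevodsky's category of motives with rational
coefficients (Definition \ref{def:mot}). This condition depends only on
the composite $|X| \to |Y| \to |Y|_\QQ$.

\begin{thm}\label{thm:A}
Let $Y$ be a simply connected smooth projective variety with
$\CH_0(Y_\CC) = \ZZ$, and let $X$ be any variety. Then every motivic map
$|X| \to |Y|$ is algebraic. In particular, a map which is rationally
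homotopic to a morphism is algebraic.
\end{thm}

The theorem applies to every rationally connected $Y$, hence to every
Fano variety, and also to some varieties of general type. Bloch's
conjecture predicts that $\CH_0(Y_\CC)=\ZZ$ whenever $Y$ has no
holomorphic forms of positive degree. Granting that conjecture, the
next result shows that the hypothesis on zero-cycles is exactly the
right one.

\begin{thm}\label{thm:B}
Let $Y$ be a simply connected smooth projective variety with a nonzero
holomorphic form of positive degree. Then there are a variety $X$ and a
rationally null-homotopic, hence motivic, map $|X| \to |Y|$ which is not
algebraic.
\end{thm}

For mixed Tate motives over number fields enough is known to replace
``motivic'' by a condition on the Galois action. Let $k = \overline\QQ$.
An open subgroup of $\Gal(k/\QQ)$ acts on the commutative algebras
$C^*(|X|;\QQ_\ell)$ and $C^*(|Y|;\QQ_\ell)$ through \'etale cohomology.
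We say that $f$ is {\it $\ell$-adically invariant} if
$\gamma f^* \gamma^{-1}$ and $f^*$ are homotopic as maps of algebras for
every $\gamma$ in some open subgroup. No compatibility between these
homotopies is required.

\begin{thm}\label{thm:C}
Let $X$ and $Y$ be varieties over $\overline \QQ$ whose motives are
mixed Tate, with $Y$ smooth, projective and simply connected. Let $\ell$
be a prime. For a continuous map $f: |X| \to |Y|$ the following are
equivalent:
\begin{enumerate}
\item $f$ is algebraic;
\item $f$ is $\ell$-adically invariant;
\item $f$ is motivic.
\end{enumerate}
\end{thm}

We note two limits of these results. The varieties $\Gamma$ that we
build are singular and reducible. Also, we do not prove that (2) implies
(3) outside the mixed Tate case, since our argument would then need the
open conjectures of Tate and Beilinson.

The obstacle in Theorem \ref{thm:A} is that $\Gamma \to X \times Y$ has
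to imitate the graph of $f$, whose homotopy fiber is the loop space
$\Omega|Y|$. The d.g.l. describes this fiber as a tower of principal
bundles, but the structure groups in the tower are not algebraic groups.
For $Y = \PP^1$ the second one is already built from the motivic complex
of weight two. What saves us is that these groups can be approximated,
in a topological sense, by finite diagrams of varieties, and that a
finite diagram of varieties can be glued into a single variety. The
hypothesis on zero-cycles makes the principal bundles locally trivial.

The outcome is a general existence theorem, Theorem \ref{thm:exist}. It
says that a fibration over a variety is algebraic in any finite range of
degrees, provided that its relative Sullivan model is built from
suitable motives. It also gives a motivic form of Quillen's realization
of graded Lie algebras (Corollary \ref{cor:quillen}).

Here is the earlier work closest to ours. Hodge structures on homotopy
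are due to Morgan \cite{morgan} and Hain \cite{hain}. Iwanari \cite{iw1}
studied the motivic cochain algebra and its cell structures, and
Dan-Cohen and Schlank \cite{ds} studied morphisms of such algebras.
Localization and rigidity for nilpotent motivic spaces were developed by
Asok, Fasel and Hopkins \cite{afh} and by Mattis \cite{mattis}; see
\cite{abh} for a survey of the comparison between algebraic and analytic
maps. We do not use these results on motivic spaces, and we make no
assumption on the $\AA^1$-homotopy sheaves of $Y$. The topological
realization of presheaves comes from Simpson \cite{simpson}, Dugger and
Isaksen \cite{di}, and Blanc \cite{blanc}. For fibrations with finite
homotopy groups we rely on the Riemann existence theorem of Artin and
Mazur \cite{am}. We also borrow the use of symmetric products from Dold
and Thom, the choice of lattices in rational homotopy types from
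Sullivan \cite{sullivan}, and an induction on gauge equivalences from
Goldman and Millson \cite{gm}.

Section 2 fixes the language and collects the facts that we quote.
Section 3 proves the existence theorem; the heart of the paper is
Propositions \ref{prop:groups} and \ref{prop:linear}. Section 4 applies
it to the motivic d.g.l. and proves Theorems \ref{thm:A} and
\ref{thm:B}. Section 5 treats the Galois action.

\section{Preliminaries}

\subsection{Conventions and Definitions}

We work with $\infty$-categories, so limits, colimits and fibers are
homotopy limits, colimits and fibers. ``Algebra'' means commutative
algebra. A map of spaces is $n$-connected if its fibers are
$(n-1)$-connected. Such maps are closed under composition, products,
base change and colimits. Complexes of chains are graded homologically,
and a complex is {\it $m$-connective} if its homology vanishes in
degrees less than $m$. ``Connective'' means $0$-connective. We write
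$\Oi P$ for the space underlying a complex $P$.

\begin{defn}
A map of connected spaces $\Phi \to \Phi'$ is an {\bf $N$-lattice} if
the Postnikov truncation $\tau_{\le N}\Phi$ is nilpotent with finitely
generated homotopy groups, and $\tau_{\le N}\Phi \to \tau_{\le N}\Phi'$
is a rationalization.
\end{defn}

Let $\Pre$ be the category of presheaves of spaces on connected affine
varieties. An affine variety is regarded as the coproduct of its
components, and a space as a constant presheaf. A presheaf is
{\it finite} if it is obtained by attaching finitely many cells
$U \times D^n$ along $U \times S^{n-1}$, with $U$ a connected affine
variety. Finite presheaves are closed under finite products and finite
colimits, and $\Pre$ is the category of their ind-objects.

\subsection{Summary of $\DM$}

Let $\dd$ be the derived category of sheaves of $\QQ$-vector spaces in
Voevodsky's $h$-topology on affine varieties. Let $\QQ_h[W]$ be the
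sheaf generated by $W$. For the next two facts see
\cite{vo1,vo2,vo3} and \cite{cd}.

\begin{fact}\label{fact:dm}
The $\QQ_h[W]$ are compact generators of $\dd$. The category $\DMe$ of
effective motives with rational coefficients is the full subcategory of
$\AA^1$-local objects of $\dd$. It is closed under colimits and
truncations, and its heart is the category of homotopy invariant sheaves
with transfers. It embeds fully faithfully in the tensor category $\DM$
of all motives, in which compact objects are dualizable.
\end{fact}

We write $L: \dd \to \DMe$ for the localization, and
$M(W) = L\QQ_h[W]$. Connectivity of motives always refers to the
truncations of $\dd$. Thus $\QQ(j)[i]$ is connective for $0\le j\le i$.

\begin{fact}\label{fact:strict}
A connective object $D$ of $\dd$ is $\AA^1$-local as soon as the maps of
spaces $\Map(\QQ_h[W],D) \to \Map(\QQ_h[W\times \AA^1],D)$ are
equivalences for all $W$.
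\end{fact}

Indeed, the homology sheaves of such a $D$ are the sheafifications of
homotopy invariant presheaves with transfers, and by Voevodsky's theorem
their cohomology is homotopy invariant.

\subsection{Four Functors}

\begin{enumerate}
\item The realization $T \mapsto |T|$ from $\Pre$ to spaces is the
colimit preserving extension of $W \mapsto W(\CC)$. It preserves finite
products and the connectivity of maps.

\item The motive $M: \Pre \to \DMe$ is the colimit preserving extension
of $W \mapsto M(W)$.

\item For a variety or a finite presheaf $T$, the dual
$A(T) = M(T)^\vee$ is an algebra in $\DM$. We have
$A(X \times Y) = A(X) \tensor A(Y)$.

\item The Betti realization $B$ is a colimit preserving tensor functor
from $\DM$ to complexes of $\QQ$-vector spaces, with
$BM(T) = C_*(|T|;\QQ)$. It preserves connectivity of effective motives,
and $BA(T) = C^*(|T|;\QQ)$ as algebras.
\end{enumerate}

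Let $\Theta$ be a functor from pointed spaces to spaces which preserves
sifted colimits. Examples are the symmetric products $\SP^n$ and
$\SP^\infty$ and the reduced free Abelian group $\widetilde\ZZ[-]$. Then
$\Theta$ is left Kan extended from finite pointed sets, so it is a
colimit of functors $K \mapsto K^j$. Hence for a pointed presheaf $K$
\begin{equation}\label{eq:theta}
|\Theta (K)| \simeq \Theta(|K|).
\end{equation}
For a connective complex $P$ of presheaves of Abelian groups, define
$|P|$ by extending $\ZZ[W] \mapsto C_*(|W|;\ZZ)$ by colimits. Then
\begin{equation}\label{eq:omega}
|\Oi P| \simeq \Oi |P|.
\end{equation}
Both sides preserve sifted colimits and finite products, so it suffices
to check this for $P = \ZZ[W]$, where it is a case of \eqref{eq:theta}.

\begin{fact}\label{fact:descent}
If $W_\bullet \to W$ is an $h$-hypercover, then
$\mathrm{colim}\, |W_\bullet| \to |W|$ is an equivalence.
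\end{fact}

For open covers this is in \cite{di}, and for proper covers it is in
\cite{blanc}. These generate the $h$-topology. So for each truncated
space $\Phi$ the presheaf $\Map(|-|,\Phi)$ is a truncated $h$-sheaf. It
therefore satisfies hyperdescent, which gives the statement.

By the {\it $n$-skeleton} of a simplicial object we mean the colimit of
its terms of degree at most $n$ over the face maps. The $n$-skeleton $Z$
of an affine hypercover of $W$ is a finite presheaf, and
$|Z| \to |W|$ is $n$-connected.

\begin{fact}[{\cite[Theorem 12.9]{am}}]\label{fact:am}
Let $\Psi$ be a connected space with finitely many nonzero homotopy
groups, all finite. Every map $|W| \to \Psi$ is, up to homotopy, the
realization of a map of presheaves $\mathrm{colim}\, W_\bullet \to \Psi$
for some \'etale hypercover $W_\bullet$ of the affine variety $W$.
\end{fact}

Here we have also used that the \'etale homotopy type does not change on
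passing from $k$ to $\CC$.

\subsection{Gluing}

Call a map of presheaves a {\it weak equivalence} if both $|-|$ and $M$
send it to an equivalence.

\begin{lemma}\label{lem:glue}
Let $Z$ be a finite presheaf over an affine variety $S$. Then $Z$ is
connected to an affine $S$-variety $V$ by weak equivalences over $S$.
Every morphism from an affine variety to $S$ which lifts to $Z$ also
lifts to $V$.
\end{lemma}

\pf Presheaves over $S$ are presheaves on connected affine
$S$-varieties. For an affine $S$-variety $V$ put
$\sing (V)(U) = \Hom_S(U \times \Delta^\bullet, V)$, where
$\Delta^\bullet$ denotes the algebraic simplices. The map
$V \to \sing(V)$ is inverted by every colimit preserving functor which
inverts the projections $U \times \AA^1 \to U$ \cite{mv}. So it is a weak
equivalence. We construct a weak equivalence $Z \to \sing(V)$ by
induction on the number of cells. This gives both assertions.

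We use the following observation. If a variety is the union of two
closed subvarieties, then $|-|$ and $M$ send the resulting square to a
pushout, by triangulation and by $h$-descent respectively. For a finite
simplicial complex $\Sigma$, let $\Delta(\Sigma)$ be the corresponding
union of faces of an algebraic simplex. The observation shows that
$U \times \Sigma \to \sing(U \times \Delta(\Sigma))$ is a weak
equivalence.

Suppose $Z_0 \to \sing(V_0)$ has been constructed, and that $Z$ is
obtained by attaching a cell along $U \times S^{n-1} \to Z_0$. For a fine
enough triangulation $\Sigma$ of the sphere, the attaching map is
represented by a simplicial map $\Sigma \to \sing(V_0)(U)$. This is an
$S$-morphism $g: U \times \Delta(\Sigma) \to V_0$. Choose a closed
embedding $j: U \times \Delta(\Sigma) \to \AA^m$, and let $\Sigma'$ be
the cone on $\Sigma$. Both arrows in
\[ V_0 \times \AA^m \xleftarrow{(g,j)} U \times \Delta(\Sigma)
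   \longrightarrow U \times \Delta(\Sigma') \]
are closed embeddings. So the union $V$ of the outer terms along the
middle one is an affine $S$-variety.

Since $\sing(V_0 \times \AA^m) \simeq \sing(V_0)$, the diagram
$Z_0 \leftarrow U \times \Sigma \to U \times \Sigma'$ maps by weak
equivalences to $\sing$ of the displayed diagram. By the observation,
the induced map $Z \to \sing(V)$ is a weak equivalence. \endpf

\section{Construction of the Variety $\Gamma$}

\begin{defn}
A motive $C \in \DMe$ is {\bf admissible} if it is compact and
connective and $H_0(BC) = 0$. An algebra $\bb'$ in $\DM$ is obtained
from $\bb$ by {\bf attaching a cell of type $C$} if
\[ \bb' = \bb \tensor_{\Sym(C^\vee[-1])} \one \]
for some map $C^\vee[-1] \to \bb$. An $A(S)$-algebra is
{\bf admissible} if it is obtained from $A(S)$ by attaching finitely
many cells of admissible type.
\end{defn}

For an algebra $R$ in complexes of $\QQ$-vector spaces, let
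$\langle R \rangle = \Map(R,\QQ)$ be its Sullivan realization. A map from
a space $K$ to $\langle R \rangle$ is the same as an algebra map
$R \to C^*(K;\QQ)$. For an $A(S)$-algebra $\bb$ put
\[ E(\bb) = |S| \times_{\langle BA(S) \rangle} \langle B\bb \rangle. \]
If $\Gamma$ is an $S$-variety, then a map of $A(S)$-algebras
$\bb \to A(\Gamma)$ induces a map $|\Gamma| \to E(\bb)$ over $|S|$.
Attaching a cell of type $C$ gives a fiber sequence
\begin{equation}\label{eq:cell}
E(\bb') \longrightarrow E(\bb) \longrightarrow \Oi (BC[1]).
\end{equation}
This section is devoted to the following theorem.

\begin{thm}\label{thm:exist}
Let $S$ be a variety, $\bb$ an admissible $A(S)$-algebra, and $N \ge 2$.
Let $K$ be a finite complex, and let $\kappa: K \to E(\bb)$ be a map
which is an $N$-lattice on every fiber over $|S|$. Then there are an
affine variety $\Gamma$, a surjective morphism $\Gamma \to S$, and a map
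of $A(S)$-algebras $\bb \to A(\Gamma)$, such that $\kappa$ lifts to an
$N$-connected map $K \to |\Gamma|$.
\end{thm}

\subsection{Approximation by finite presheaves}

\begin{defn}
A presheaf $T$ is {\bf approximable} if, for every $n$, each map from a
finite presheaf to $T$ factors through a finite presheaf $Z \to T$ with
$|Z| \to |T|$ $n$-connected.
\end{defn}

\begin{lemma}\label{lem:closure}
Approximable presheaves are closed under finite products, finite
colimits and geometric realizations. If $T = \mathrm{colim}\, T_j$ is a
sequential colimit of approximable presheaves and the connectivity of
$|T_j| \to |T|$ tends to infinity, then $T$ is approximable.
\end{lemma}

\pf The assertions on products and on sequential colimits follow from
the definition and the compactness of finite presheaves.

Let $T$ be the pushout of $T_1 \leftarrow T_0 \to T_2$. This diagram is a
filtered colimit of diagrams $Z_1 \leftarrow Z_0 \to Z_2$ of finite
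presheaves \cite[5.3.5.15]{lurie}. A given map from a finite presheaf to
$T$ factors through the pushout of one of them. Factor $Z_0 \to T_0$
through a finite $Z_0'$ with $|Z_0'| \to |T_0|$ $n$-connected. Then factor
$Z_i \amalg_{Z_0} Z_0' \to T_i$ through a finite $Z_i'$ in the same way.
The pushout of $Z_1' \leftarrow Z_0' \to Z_2'$ is the required
approximation.

Finally, a geometric realization is the colimit of its skeleta. \endpf

\begin{lemma}\label{lem:bundle}
Let a presheaf of groups $H$ act on a presheaf $\Phi$. Let $E \to T$ be
the pullback of the universal bundle $\Phi/H \to */H$ along a map
$T \to */H$.
\begin{enumerate}
\item[a.] The map $|E| \to |T|$ is the pullback of
$|\Phi|/|H| \to */|H|$.
\item[b.] If $T$ and $\Phi$ are approximable, then so is $E$.
\end{enumerate}
\end{lemma}

\pf a. Both sides preserve colimits in $T$, so we may take $T$ to be a
connected affine variety. The space of maps $T \to */H$ is connected, so
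$E \simeq T \times \Phi$. Now use that realization preserves products.

b. A map from a finite presheaf to $E$ factors through $E \times_T Z$,
for some finite $Z \to T$ with $|Z| \to |T|$ $n$-connected. By part a,
$|E \times_T Z| \to |E|$ is $n$-connected. The presheaf $E \times_T Z$ is
built by finite colimits from presheaves $U \times \Phi$, so it is
approximable. \endpf

\subsection{The structure groups}

\begin{defn}
A complex $P$ of presheaves of Abelian groups, in non-negative degrees,
is {\bf standard} if it has a subcomplex $I$ with the following
properties. Each $I_i$ is $\widetilde\ZZ[K_i]$ for a finite wedge $K_i$
of pointed connected affine varieties. The quotient $P/I$ is a constant
complex of finitely generated groups, and $H_0(P/I) = 0$.
\end{defn}

If $P$ is standard, the groups $H_i|P|$ are finitely generated and
$H_0|P| = 0$.

\begin{prop}\label{prop:groups}
If $P$ is standard, then $\Oi P$ is approximable.
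\end{prop}

\pf Let $K$ be a finite pointed presheaf with $|K|$ connected. We first
show that $\widetilde\ZZ[K]$ is approximable.

The strict quotient $\SP^n(K) = K^n/\Sigma_n$ is the colimit of the fixed
point objects $(K^n)^H$ over the orbit category of $\Sigma_n$. These
objects are powers of $K$, and the orbit category has finitely many
morphisms. So $\SP^n(K)$ is the geometric realization of a simplicial
object with finite terms, and it is approximable.

For a connected space $J$ the map $\SP^n(J) \to \SP^\infty(J)$ is
$n$-connected. For a wedge of circles it is the inclusion of the
$n$-skeleton of a torus \cite{ong}. The general case follows because $J$
is the geometric realization of a simplicial object whose terms are
wedges of circles. By \eqref{eq:theta} and Lemma \ref{lem:closure},
$\SP^\infty(K)$ is approximable.

For a pointed set $J$, the monoid $\SP^\infty(J)$ acts diagonally on
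$\SP^\infty(J) \times \SP^\infty(J)$. This action is free on the pairs
with disjoint supports, and the set of orbits is $\widetilde\ZZ[J]$.
Hence $\widetilde\ZZ[K]$ is the realization of a bar construction whose
terms are finite powers of $\SP^\infty(K)$. So it is approximable.

Now let $0 \to P' \to P'' \to P''' \to 0$ be an exact sequence of
complexes in non-negative degrees. Then $\Oi P''$ is the fiber of a map
from $\Oi P'''$ to $\Oi(P'[1]) = */\Oi P'$. By Lemma \ref{lem:bundle},
approximability is preserved by such extensions. We have
$\Oi(I_i[i]) = \widetilde\ZZ[S^i \wedge K_i]$. So $\Oi$ of each finite
stage $I_m \to \cdots \to I_0$ is approximable, and so is $\Oi I$ by
Lemma \ref{lem:closure}. Finally $\Oi(P/I)$ is a connected simple space
with finitely generated homotopy groups. It has a cell structure with
finite skeleta, so it is approximable too. \endpf

\subsection{Representing a motivic class}

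By a map $P \to C$ from a complex of presheaves to a motive, we mean a
map in $\dd$ from the sheafification of $P \tensor \QQ$. It induces a map
$|P| \tensor \QQ \to BC$.

\begin{prop}\label{prop:linear}
Let $\Gamma$ be an affine variety, $C$ an admissible motive,
$c: M(\Gamma) \to C[1]$ a map, and $n \ge 1$. There are a standard complex
$P$ and a map $P \to C$ such that
\begin{enumerate}
\item $|P| \tensor \QQ \to BC$ is $n$-connected;
\item $c$ is induced by a chain map
$\ZZ[\Gamma_\bullet] \to P[1] \tensor \QQ$, for some affine
$h$-hypercover $\Gamma_\bullet$ of $\Gamma$.
\end{enumerate}
\end{prop}

\pf Call an object of $\dd$ {\it small} if it is obtained from $0$ in
finitely many steps, each of which either adds a summand $\QQ_h[W]$ or
takes the cone of a map from $\QQ_h[W][i]$ with $i \ge 0$.

{\it Step 1.} Let $D$ be connective. Write
$\QQ_h[W \times \AA^1] = \QQ_h[W] \oplus J_W$. Cone off all maps
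$J_W[i] \to D$ with $i \ge 0$, and repeat this countably often. The colimit
is connective and satisfies the hypothesis of Fact \ref{fact:strict}, so
it is $LD$. Thus $L$ preserves connectivity. If $D$ is small, then by
compactness every map $\QQ_h[W][i] \to LD$ factors through a stage
$D \to D' \to LD$ which involves only finitely many of these cones. Such a
$D'$ is small, and $LD \simeq LD'$.

{\it Step 2.} Since $C$ is connective, it can be built in $\dd$ from
possibly infinitely many cells $\QQ_h[W][i]$ with $i \ge 0$. As
$\QQ_h[\Gamma]$ is compact, $c$ factors through $D[1]$ for some small
$D \to C$.

We now enlarge $D$ until the cone $Q$ of $LD \to C$ is
$(n+1)$-connective. Suppose that $Q$ is $m$-connective, with $m \ge 0$.
The maps $M(W)[m] \to Q$ are jointly surjective on $H_m$. We claim that
finitely many of them suffice. Let $Q_\alpha$ run over the cones of
finite sums of these maps. The filtered colimit of the $H_m(Q_\alpha)$
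is zero, and $Q$ is compact in $\DMe$. So $Q \to H_m(Q_\alpha)[m]$
vanishes for some $\alpha$. This map is surjective on $H_m$, so
$H_m(Q_\alpha) = 0$. Taking a disjoint union, we obtain one map
$M(W)[m] \to Q$ with $(m+1)$-connective cone.

If $m = 0$, we may use throughout only maps which lift to $C$, and we
replace $D$ by $D \oplus \QQ_h[W]$. If $m \ge 1$, the boundary map
$\QQ_h[W][m-1] \to LD$ factors through some $D'$ as in Step 1, and it comes
with a null-homotopy in $C$. We replace $D$ by the cone of
$\QQ_h[W][m-1] \to D'$. In both cases $Q$ is replaced by the cone of
$M(W)[m] \to Q$. After $n+1$ steps, $BLD \to BC$ is $n$-connected.

{\it Step 3.} By Verdier's hypercovering theorem \cite{dhi}, a map in
$\dd$ from $\QQ_h[W][i]$ to the sheafification of a complex of presheaves
is induced by a chain map from $\QQ[W_\bullet][i]$, for some affine
hypercover $W_\bullet$. By induction on cells, $D$ is therefore the
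sheafification of a complex
\[ \cdots \to \QQ[U_2] \to \QQ[U_1] \to \QQ[U_0] \]
with the $U_i$ affine varieties. The same theorem gives the chain map in
(2).

Each differential is a finite linear combination of morphisms. So
suitable multiples of the $\ZZ[U_i]$ form a subcomplex $P$. Taking the
degree on each component maps $P$ onto a constant complex of finitely
generated groups, and the kernel $I$ has the required form. The group
$H_0(P/I) = H_0|P|$ is finite, because $H_0(BC) = 0$. We replace $P_0$ by
the kernel of $P_0 \to H_0(P/I)$. This makes $P$ standard and does not
change $P \tensor \QQ$. \endpf

\subsection{Proof of Theorem \ref{thm:exist}}

By Jouanolou's trick \cite{jo} we may assume that $S$ is affine. Let
$A(S) = \bb_0 \to \bb_1 \to \cdots \to \bb_r = \bb$ be the cell
attachments. Fix $n > N + r + \dim K + 3$.

\medskip
{\it The rational part.} For $0 \le j \le r$ we construct
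\begin{itemize}
\item an affine variety $\Gamma$ surjecting onto $S$,
\item a map $\bb_j \to A(\Gamma)$ such that $|\Gamma| \to E(\bb_j)$ is an
$(N+r-j)$-lattice on every fiber over $|S|$,
\item a lift $\sigma: K \to |\Gamma|$ of the map $K \to E(\bb_j)$.
\end{itemize}
For $j=0$ take $\Gamma = S$. Suppose this is done for $j$, and let the
next cell have type $C$. The attaching map gives
$C^\vee[-1] \to A(\Gamma)$, that is, a map $c: M(\Gamma) \to C[1]$. By
\eqref{eq:cell}, the map $K \to E(\bb_{j+1})$ amounts to a null-homotopy
$\nu$ of the composite $K \to |\Gamma| \to \Oi(BC[1])$.

Apply Proposition \ref{prop:linear}, and let $Z$ be the $n$-skeleton of
$\Gamma_\bullet$. We obtain a map of presheaves
$Z \to \Oi(P[1] \tensor \QQ)$. Since $n$ is large compared with $\dim K$,
the map $\sigma$ lifts to $|Z|$, and $\nu$ lifts to a null-homotopy in
$\Oi(|P|[1] \tensor \QQ)$. Now $P \tensor \QQ$ is the filtered union of
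the complexes $\frac1a P$, and both $Z$ and $K$ are finite. After
replacing $P$ by some $\frac1a P$, we may assume that the map lands in
$\Oi(P[1])$ and that the null-homotopy takes place in $\Oi(|P|[1])$.

Let $T$ be the fiber of $Z \to \Oi(P[1])$ in $\Pre$. By Proposition
\ref{prop:groups} and Lemma \ref{lem:bundle}, $T$ is approximable. By the
same lemma and \eqref{eq:omega}, there is a map of fiber sequences
\begin{equation}\label{eq:compare}
\begin{array}{ccccc}
|T| & \longrightarrow & |Z| & \longrightarrow & \Oi(|P|[1]) \\
\downarrow & & \downarrow & & \downarrow \\
E(\bb_{j+1}) & \longrightarrow & E(\bb_j) & \longrightarrow & \Oi(BC[1]).
\end{array}
\end{equation}
By construction, $K \to E(\bb_{j+1})$ lifts to $|T|$.

Replace the first two columns of \eqref{eq:compare} by their fibers over
a point of $|S|$. The middle vertical map is then an $(N+r-j)$-lattice.
So is the right one, and its source and target are simply connected. The
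fiber of a map from a nilpotent space to a simply connected space is
connected and nilpotent, and rationalization preserves such fibers. Hence
the left vertical map is an $(N+r-j-1)$-lattice.

The map $\Gamma_0 \to Z$ lifts to $T$, because $\Oi(P[1])$ has connected
spaces of sections. Factor this lift through a finite presheaf $Z' \to T$
with $|Z'| \to |T|$ $n$-connected. The map $K \to |T|$ lifts to $|Z'|$.
The class $c$ has a given null-homotopy on $Z'$, and this is a map
$\bb_{j+1} \to A(Z')$ inducing $|Z'| \to |T| \to E(\bb_{j+1})$. By Lemma
\ref{lem:glue} we may replace $Z'$ by an affine variety over $\Gamma$. It
surjects onto $\Gamma$, since $\Gamma_0$ does. This completes the
induction.

\medskip
{\it The finite part.} We now have $\sigma: K \to |\Gamma|$ over
$E(\bb)$. On each fiber over $|S|$, both spaces are $N$-lattices in the
fiber of $E(\bb)$. So on these fibers $\sigma$ induces maps of $\pi_i$
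with finite kernel and image of finite index, for $i \le N$. Hence the
fibers of $\sigma$ are nonempty, have finitely many components, and have
finite $\pi_i$ for $i \le N-1$.

Factor $\sigma$ as $K \to E \to |\Gamma|$ by taking the fiberwise
$(N-1)$-truncation. Then $K \to E$ is $N$-connected. Over each component
of $\Gamma$, the fibration $E$ has a fiber $\Phi$ with finite total
homotopy. It is classified by a map to $*/\mathrm{Aut}(\Phi)$, which also
has finite total homotopy. By Fact \ref{fact:am}, the classifying map is
defined on an \'etale hypercover, which we may take to be affine.

Let $T$ be the associated $\Phi$-bundle on the $n$-skeleton of this
hypercover. The space $\Phi$ has a cell structure with finite skeleta. By
Lemma \ref{lem:bundle}, $T$ is approximable and $|T| \to E$ is
$n$-connected. Exactly as before, we approximate $T$ and glue. We obtain
an affine variety $\Gamma'$ surjecting onto $\Gamma$, with an
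$n$-connected map $|\Gamma'| \to E$ over $|\Gamma|$. The map $K \to E$
lifts to $|\Gamma'|$, and the lift is $N$-connected. So $\Gamma'$ has all
the required properties. \endpf

\section{Applying the Construction to the Motivic Lie Algebra}

\subsection{The d.g.l. in $\DM$}

Let $Y$ be a simply connected variety with a base point, and let
$\widetilde M(Y)$ be its reduced motive. Let $\fl_m$ be the image of the
Dynkin idempotent on $(\widetilde M(Y)[-1])^{\tensor m}$. This is the
$m$-th term of Gartz's d.g.l. $\pp$, formed in $\DM$. The quotient
$\pp^n$ has terms $\fl_1, \ldots, \fl_n$. As in \cite[Section 5]{gartz},
its dual is the part of length at most $n$ of the indecomposables of the
bar construction on cochains, that is, of the Harrison complex. We use
$\pp^n$ through its Chevalley--Eilenberg algebra $\aa_n$.

\begin{prop}\label{prop:koszul}
There is a sequence of augmented algebras
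$\one = \aa_0 \to \aa_1 \to \cdots$ with colimit $A(Y)$, in which $\aa_m$
is obtained from $\aa_{m-1}$ by attaching a cell of type $\fl_m[1]$. The
map $\Omega|Y| \to \Omega\langle B\aa_n \rangle$ is an $n$-lattice.
\end{prop}

\pf For a strict non-unital commutative d.g. algebra $I$, let $\aa_n$ be
the cobar construction on the part of length at most $n$ of the Harrison
complex of $I$. Each $\aa_n$ is obtained from the previous one by freely
adjoining the Harrison chains of length $n$. The union of the $\aa_n$ is
a resolution of $\one \oplus I$, because the commutative operad is Koszul
\cite[Chapters 11 and 13]{lv}.

Apply this to the universal $I$. This is the functor represented by a
one-element set, in the tensor category of complexes of contravariant
functors from finite sets and surjections to $\QQ$-vector spaces. Its
tensor powers are projective, so the strict constructions agree with the
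derived ones. The augmentation ideal $\widetilde M(Y)^\vee$ of $A(Y)$
determines a colimit preserving tensor functor from the derived category
of these functors to $\DM$. The image of the universal sequence is the
one we want.

By Sullivan's theory \cite{sullivan},
$|Y|_\QQ = \langle BA(Y) \rangle = \lim \langle B\aa_m \rangle$. The
fiber of the $m$-th map of this tower is $\Oi(B\fl_m[1])$. It is
$m$-connected, since $Y$ is simply connected. So
$|Y|_\QQ \to \langle B\aa_n \rangle$ is an isomorphism on $\pi_i$ for
$i \le n+1$. \endpf

\begin{defn}\label{def:mot}
A continuous map $f: |X| \to |Y|$ is {\bf motivic} if for every $n$ there
is a map of algebras $\varphi_n: \aa_n \to A(X)$ in $\DM$ such that
$B\varphi_n$ is homotopic, as a map of algebras, to
\[ B\aa_n \longrightarrow C^*(|Y|;\QQ) \xrightarrow{\ f^*\ } C^*(|X|;\QQ). \]
\end{defn}

A map $\varphi_n$ is the Koszul dual form of a morphism from the d.g.l.
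of $X$ to $\pp^n$. The condition holds if $f^*$ is the realization of a
map of algebras $A(Y) \to A(X)$. In particular it holds for morphisms of
varieties. It depends only on the homotopy class of $|X| \to |Y|_\QQ$.

\subsection{Motivic maps are algebraic}

The following statement contains Theorem \ref{thm:A}, and does not
require $Y$ to be smooth or projective.

\begin{thm}\label{thm:main}
Let $Y$ be a simply connected variety such that $\widetilde M(Y)$ is
$1$-connective. Then every motivic map $f: |X| \to |Y|$ is algebraic.
Moreover $\Gamma \to X \times Y$ may be taken to be surjective.
\end{thm}

To see that this applies in Theorem \ref{thm:A}, recall that for smooth
projective $Y$ the sheaf $H_0(M(Y))$ has the value
$\CH_0(Y_F) \tensor \QQ$ on a function field $F$. If
$\CH_0(Y_\CC) = \ZZ$, all these groups are $\QQ$, by the decomposition of
the diagonal \cite{bs}. A homotopy invariant sheaf with transfers which
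vanishes on function fields is zero. So $H_0(\widetilde M(Y)) = 0$.

\medskip
\pf Tensor products of connective motives are connective, so each
$\fl_m$ is connective. It is also compact, and $B\fl_m$ is
$m$-connective. Hence $\fl_m$ is admissible.

Fix $N \ge 2$ and put $S = X \times Y$. Use $\varphi_N$ to form the
$A(S)$-algebras
\[ \bb_m = A(X) \tensor_{\aa_m} A(Y), \qquad 0 \le m \le N. \]
Then $\bb_0 = A(S)$. We claim that $\bb_m$ is obtained from $\bb_{m-1}$ by
attaching a cell of type $\fl_m$.

An $A(S)$-algebra $R$ receives two maps from $\aa_m$, and a map
$\bb_m \to R$ is a path between them. There is a fiber sequence
\[ \Map(\aa_m,R) \to \Map(\aa_{m-1},R) \to \Map_{\DM}(\fl_m^\vee[-2],R). \]
A path in the middle space between the images of our two points
determines a loop in the last space, that is, a map
$\fl_m^\vee[-1] \to R$. Lifts of the path are null-homotopies of this
map. The claim follows by Yoneda's Lemma. Thus $\bb_N$ is admissible.

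We have
\[ E(\bb_N) = |X| \times_{\langle B\aa_N \rangle} |Y|. \]
The homotopy in Definition \ref{def:mot} gives a map $\kappa$ to this
space from $|X| = |X| \times_{|Y|} |Y|$, lying over the graph
$(\mathrm{id},f): |X| \to |S|$. On each fiber over $|S|$, the map $\kappa$
is $\Omega|Y| \to \Omega\langle B\aa_N \rangle$, which is an $N$-lattice.

The space $|X|$ has the homotopy type of a finite complex, so Theorem
\ref{thm:exist} applies. It gives a surjection
$(p,q): \Gamma \to X \times Y$ and an $N$-connected map
$\sigma: |X| \to |\Gamma|$ lifting $(\mathrm{id},f)$. \endpf

Taking $X$ to be a point gives an algebraic substitute for the path
fibration.

\begin{cor}
A simply connected smooth projective variety with $\CH_0(Y_\CC) = \ZZ$
is, for every $N$, the image of an $N$-connected affine variety.
\end{cor}

\subsection{The obstruction from holomorphic forms}

We prove Theorem \ref{thm:B}. Let $d = \dim Y$, and let $\omega$ be a
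nonzero holomorphic $i$-form on $Y$ with $i > 0$.

\medskip
\pf Let $\Phi$ be the fiber of $|Y| \to |Y|_\QQ$. The base is simply
connected and has the mod $2$ homology of a point. So
$H_*(\Phi;\ZZ/2) \cong H_*(|Y|;\ZZ/2)$. Choose a finite simplicial complex
$\Sigma$ and a map $\Sigma \to \Phi$ which hits the mod $2$ fundamental
class of $Y$. Let $X$ be the variety $\Delta(\Sigma)$, so that
$|X| \simeq \Sigma$. The resulting map $f: |X| \to |Y|$ is rationally
null-homotopic, and is nonzero on $H_{2d}(-;\ZZ/2)$.

Suppose that $\Gamma, p, q, \sigma$ are as in Definition \ref{def:alg},
with $N > i$. Then $q$ is nonzero on $H_{2d}(-;\ZZ/2)$. So its image lies
in no proper closed subvariety of $Y$, and some smooth open subset $U$ of
$\Gamma$ dominates $Y$. The pullback of $\omega$ to $U$ is nonzero, and it
extends holomorphically to a smooth compactification. By \cite{deligne}
its class in $H^i(|U|;\CC)$ is nonzero. Thus $q^*[\omega] \neq 0$.

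On the other hand $\sigma^*$ is injective on $H^i$, and
$\sigma^* q^*[\omega] = f^*[\omega] = 0$. This is a contradiction. \endpf

\section{Comparison with the Galois Action}

\subsection{Basic Facts}

In this section $k = \overline\QQ$, and d.g. algebras and d.g.l.s are
graded cohomologically, except in Corollary \ref{cor:quillen}. A motive
is {\it mixed Tate} if it lies in the thick subcategory generated by the
$\QQ(j)$. Let $X$ and $Y$ be as in Theorem \ref{thm:C}. Choose a number
field $k_0$ over which $X$, $Y$ and the base point are defined, and over
which their motives are mixed Tate.

\begin{fact}[\cite{levine,dg,iw2}]\label{fact:tate}
The localizing subcategory of motives over $k_0$ generated by the
$\QQ(j)$ is, as a tensor category, the derived category of
representations of an affine group scheme $G = U \rtimes \GG_m$ over
$\QQ$. The functor $B$ forgets the action. The group $U$ is
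pro-unipotent, and $H^i(G,-) = 0$ for $i \ge 2$.
\end{fact}

As the characteristic is zero, algebras in this category are represented
by commutative d.g. algebras with an action of $G$.

\begin{fact}[\cite{soule,dg}]\label{fact:dense}
The Galois action on $\ell$-adic realizations of these motives is given by
a homomorphism $\rho: \Gal(k/k_0) \to G(\QQ_\ell)$. The image of every
open subgroup is Zariski dense.
\end{fact}

The density follows from two statements. The cyclotomic character has
infinite image. Also, the maps
$H^1(G,\QQ(j)) \tensor \QQ_\ell \to H^1(k_0,\QQ_\ell(j))$ are injective, by
Kummer theory for $j=1$ and by Soul\'e's theorem for $j \ge 2$.

Write $\CE(\fp)$ for the Chevalley--Eilenberg algebra of a finite
dimensional nilpotent d.g.l. $\fp$. For a commutative d.g. algebra $R$,
the maps $\CE(\fp) \to R$ are the Maurer--Cartan elements of
$\fg = R \tensor \fp$. Two such maps are homotopic if and only if the
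elements are in the same orbit of the gauge group $\exp(\fg^0)$
\cite{hinich}.

\begin{lemma}\label{lem:model}
The algebra $\aa_n$ is represented by $\CE(\fp)$, for a finite
dimensional nilpotent d.g.l. $\fp$ with an action of $G$. The algebra
$A(X)$ is represented by an algebra $R$ whose terms are injective
$G$-modules.
\end{lemma}

\pf A complex of $G$-modules is the filtered union of its finite
dimensional subcomplexes. So each attaching map of $\aa_n$ is represented
by a chain map from a finite dimensional complex to the augmentation
ideal of the previous stage. Hence $\aa_n$ has a model
$\mm = \Sym(V_1 \oplus \cdots \oplus V_n)$ with the $V_m$ finite
dimensional.

Give $V_m$ a positive weight $w_m$, increasing so quickly with $m$ that
the attaching maps lower weight. The associated graded algebra of $\mm$
is then free. Let $\fp$ be dual to the part of weight at most $w_n$ of
the Harrison complex of $\mm$. It is finite dimensional and nilpotent.
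The Harrison complex of a free algebra is quasi-isomorphic to its
complex of generators, so the omitted graded pieces are acyclic.
Therefore $\CE(\fp) \to \mm$ is a quasi-isomorphism on each graded piece,
and hence a quasi-isomorphism.

For the second assertion, tensor any model of $A(X)$ with the polynomial
de Rham complex of $G/\GG_m \cong U$. This complex is a resolution of
$\QQ$ by modules induced from $\GG_m$. \endpf

\subsection{Invariant Maurer--Cartan elements}

Fix $\fp$ and $R$ as in Lemma \ref{lem:model}, and put
$\fg = R \tensor \fp$. The lower central series of $\fp$ gives a finite
filtration $F^i$ of $\fg$ by $G$-stable d.g. ideals. Each
$\mathrm{gr}^i\fg$ has finite dimensional cohomology and injective
terms. Since $\fg$ is nilpotent, every finite subset lies in a finite
dimensional $G$-stable sub-d.g.l.

\begin{lemma}\label{lem:gauge}
Every element of $\fg$ lies in a finite dimensional $G$-stable sub-d.g.l.
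$\fh$ with the following property. Over any extension field of $\QQ$, two
Maurer--Cartan elements of $\fh$ which are gauge equivalent in $\fg$ are
gauge equivalent in $\fh$.
\end{lemma}

\pf We arrange that $\mathrm{gr}^i\fh \to \mathrm{gr}^i\fg$ is surjective
on $H^0$ and injective on $H^1$, for $i = 1, 2, \ldots$ in turn. At the
$i$-th step, choose finitely many elements of $F^i\fg^0$ whose images
include representatives of a basis of $H^0(\mathrm{gr}^i\fg)$ and
primitives for the kernel on $H^1$. Adjoin the $G$-module they span to
$\fh$, and take the d.g.l. generated. This does not change
$\mathrm{gr}^j\fh$ for $j<i$. It adds only coboundaries to
$\mathrm{gr}^i\fh^1$. So the conditions now hold up to $i$.

The rest is the induction of \cite{gm}. Let $x, y \in \fh$ be
Maurer--Cartan elements with $y = \exp(a) \cdot x$ and $a \in F^i\fg^0$.
Then $da \equiv x - y$ modulo $F^{i+1}$. By the two conditions,
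$a \equiv b + de$ modulo $F^{i+1}$, for some $b \in F^i\fh^0$ and
$e \in F^i\fg^{-1}$. The element $\exp(de + [x,e])$ fixes $x$. So
\[ \exp(-b)\exp(a)\exp(-de-[x,e]) \in \exp(F^{i+1}\fg^0) \]
carries $x$ to $\exp(-b) \cdot y \in \fh$. We conclude by descending
induction on $i$. \endpf

\begin{prop}\label{prop:fixed}
Let $x \in \fg$ be a Maurer--Cartan element, and let $\Lambda$ be an
extension field of $\QQ$. Suppose that $g(x)$ is gauge equivalent to $x$
in $\fg \tensor \Lambda$ for all $g$ in a Zariski dense subset of
$G(\Lambda)$. Then $x$ is gauge equivalent in $\fg$ to a $G$-invariant
element.
\end{prop}

\pf Choose $\fh$ containing $x$ as in Lemma \ref{lem:gauge}. The group
$G$ acts on $\fh$ through an algebraic quotient $G_1$. Let $H$ be the
stabilizer of $x$ in the algebraic group $\exp(\fh^0) \rtimes G_1$. The
image of $H$ in $G_1$ is closed. By the hypothesis and the lemma it is
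dense. So $H \to G_1$ is surjective, with unipotent kernel.

Since $H^2(G,-) = 0$, the map $G \to G_1$ lifts to $H$. The lift has the
form $g \mapsto (u(g),g)$, where $u$ is a cocycle with values in
$\exp(\fg^0)$ and $u(g) \cdot g(x) = x$. The modules
$\mathrm{gr}^i\fg^0$ are injective. By induction on $i$, it follows that
$u(g) = v^{-1}g(v)$ for some $v \in \exp(\fg^0)$. Then
\[ g(v \cdot x) = v\,u(g) \cdot g(x) = v \cdot x, \]
so $v \cdot x$ is invariant. \endpf

\subsection{Comparison}

We can now prove Theorem \ref{thm:C}.

\medskip
\pf (3) $\Rightarrow$ (1). The motive $\widetilde M(Y)$ is mixed Tate, and
the cohomology of $Y$ is pure. So $\widetilde M(Y)$ is an iterated
extension of motives $\QQ(j)[2j]$ with $j \ge 1$. These are
$1$-connective, so Theorem \ref{thm:main} applies.

(2) $\Rightarrow$ (3). Fix $n$. The map $B\aa_n \to C^*(|X|;\QQ)$ induced
by $f$ is given by a Maurer--Cartan element $x \in \fg$. The map
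$\aa_n \to A(Y)$ is defined over $k_0$. So (2) implies that
$\rho(\gamma)(x)$ is gauge equivalent to $x$ in $\fg \tensor \QQ_\ell$, for
all $\gamma$ in an open subgroup. By Fact \ref{fact:dense} and
Proposition \ref{prop:fixed}, we may take $x$ to be $G$-invariant. It is
then an equivariant map $\CE(\fp) \to R$. By Fact \ref{fact:tate} this
gives the required $\varphi_n$.

(1) $\Rightarrow$ (2). All cochains now have coefficients in $\QQ_\ell$.
Let $\mm$ be the part of the minimal model of $C^*(|Y|)$ generated in
degrees at most $2\dim X$. Two algebra maps $C^*(|Y|) \to C^*(|X|)$ which
are homotopic on $\mm$ are homotopic. Indeed, the obstruction to extending
a homotopy over a generator of degree $i$ lies in $H^i(|X|)$.

Choose $\Gamma, p, q, \sigma$ with $N > 2\dim X + 1$. Since $p$ is
$(N+1)$-connected, there is a map $\psi: \mm \to C^*(|X|)$ with
$q^*|_\mm \simeq p^*\psi$. Then
$f^*|_\mm \simeq \sigma^*p^*\psi \simeq \psi$. Let $\gamma$ fix a number
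field over which $\Gamma$, $p$ and $q$ are defined. It commutes with
$p^*$ and $q^*$, so
\[ (\gamma f^* \gamma^{-1})|_\mm
   \simeq (\gamma\sigma^*\gamma^{-1})\, q^*|_\mm
   \simeq (\gamma\sigma^*\gamma^{-1})\, p^*\psi
   \simeq \psi. \]
Hence $\gamma f^*\gamma^{-1} \simeq f^*$. \endpf

In particular, condition (2) is independent of $\ell$. Taking
$X = \AA^j - \{0\}$ identifies the Tate classes in the odd homotopy groups.

\begin{cor}
Let $Y$ be as in Theorem \ref{thm:C}, let $j \ge 2$, and let
$\alpha \in \pi_{2j-1}|Y|$. The corresponding map
$|\AA^j - \{0\}| \to |Y|$ is algebraic if and only if an open subgroup of
the Galois group acts on the image of $\alpha$ in
$\pi_{2j-1}|Y| \tensor \QQ_\ell$ by the $j$-th power of the cyclotomic
character.
\end{cor}

\pf The homotopy classes of algebra maps
$C^*(|Y|;\QQ_\ell) \to C^*(|X|;\QQ_\ell)$ form the Galois module
$\pi_{2j-1}|Y| \tensor \QQ_\ell(-j)$. \endpf

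\begin{cor}
Let $X$ and $Y$ be simply connected smooth projective surfaces over
$\overline\QQ$ with mixed Tate motives. Then every homotopy equivalence
$f: |X| \to |Y|$ is algebraic.
\end{cor}

\pf An open subgroup of the Galois group acts on $H^{2j}$ of both
surfaces by the same scalars. For $\gamma$ in this subgroup, the
automorphism $\gamma f^*\gamma^{-1}(f^*)^{-1}$ acts trivially on
cohomology. Homotopy classes of such automorphisms form the
$\QQ_\ell$-points of a unipotent group. Its arithmetic subgroups are
commensurable with the group of homologically trivial self-equivalences
of $|X|$ \cite{sullivan}. The latter group is finite \cite{ch}, so the
unipotent group is trivial. \endpf

For example, a Barlow surface has a Tate motive \cite{voisin}, and it is
homotopy equivalent to the blow-up of $\PP^2$ in eight points. All
homotopy equivalences between the two are algebraic, although the Barlow
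surface is of general type and is dominated by no rational surface.

\begin{remark}
Proposition \ref{prop:fixed} applies to any dense subgroup of $G$. If
$k_0 = \QQ$, the Tannaka group of mixed Hodge structures maps onto $G$
\cite{dg}. In that case a map whose complex homotopy class is fixed by
this group is algebraic. This is an analog of the Hodge conjecture for
homotopy classes.
\end{remark}

We end with the case $S = \mathrm{Spec}\, k$ of Theorem \ref{thm:exist}. It
is a motivic form, in a finite range of degrees, of Quillen's theorem that
every connected graded Lie algebra is a homotopy Lie algebra
\cite{quillen}.

\begin{cor}\label{cor:quillen}
Let $\fp = \bigoplus_{i=1}^N \fp_i$ be a graded Lie algebra in finite
dimensional representations of $G$, with $\fp_i$ in homological degree
$i$. Suppose that $\fp_i$ is an iterated extension of the $\QQ(j)$ with
$0 \le j \le i+1$. Then there are a simply connected affine variety
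$\Gamma$ and a map of algebras $\CE(\fp) \to A(\Gamma)$ in $\DM$ which
induces an isomorphism of graded Lie algebras
$\pi_{*+1}|\Gamma| \tensor \QQ \cong \fp$ in degrees at most $N$.
\end{cor}

\pf The algebra $\CE(\fp)$ is obtained from $\one$ by attaching cells of
types $\fp_i[i+1]$, and these are admissible. Its Sullivan realization is
simply connected, with homotopy Lie algebra $\fp$. It is the
rationalization of a simply connected complex with finite skeleta
\cite{sullivan}. Apply Theorem \ref{thm:exist}, with $N+2$ in place of
$N$, to a high skeleton of this complex. \endpf

\end{document}
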